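\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{tm}{Theorem}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[tm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[tm]{Remark}

\newcommand{\dd}{\mathrm{d}}
\numberwithin{tm}{section}
\numberwithin{equation}{section}

\begin{document}
\title{On the blow-up rate and the onset of condensation\\ in the theory of weak turbulence\\ for the nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the singularities of the isotropic weak turbulence equation for the cubic Schr\"odinger equation, and of the isotropic Nordheim equation for bosons. The initial data are bounded, have finite mass and energy, and satisfy a mild regularity condition. We prove that every blow-up has the self-similar rate: the supremum of frequency times spectrum is comparable to $(T-t)^{-1/2}$, with absolute constants. At the blow-up time the spectrum lies between two power laws with absolute exponents in $(1,\frac32)$. Every weak continuation is free of condensate at time $T$ and has one at all later times, with a mass that initially lies between two powers of $t-T$. Thus blow-up and the onset of condensation are simultaneous. For the weak turbulence equation all nonzero data in our class blow up.
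\end{abstract}

\section{Introduction}
In the theory of weak turbulence, a weakly nonlinear wave equation with random data is replaced by a kinetic equation for the spectrum of its solutions. For the cubic Schr\"odinger equation in three dimensions this step has been justified for as long as the kinetic solution remains smooth (cf.~\cite{DH23}). Kinetic solutions can, however, become singular in finite time. The singularity is expected to mark both the breakdown of the derivation (cf.~\cite{EV26}) and the birth of a condensate.

An isotropic spectrum $f=f(t,x)$, where $x>0$ is the frequency, satisfies in suitable units
\begin{equation}\label{eq:main}
\begin{split}
\partial_tf(x)=\frac1{\sqrt x}\iint\mu(y,z;x)\Big[&f(y)f(z)\big(\sigma+f(x)+f(w)\big)\\
&-f(x)f(w)\big(\sigma+f(y)+f(z)\big)\Big]\dd y\dd z,
\end{split}
\end{equation}
with $\sigma=0$, $w=y+z-x$, and
\[
\mu(y,z;x)=\sqrt{\big(\min\{x,y,z,y+z-x\}\big)_+}.
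\]
For $\sigma=1$, \eqref{eq:main} is the Nordheim equation for bosons with hard sphere interactions. We treat both cases. The mass density is $g=\sqrt xf$, the mass $M=\int g\,\dd x$ and the energy $E=\int xg\,\dd x$ are conserved, and a condensate is an atom of $g$ at the origin.

The late stage of the evolution for $\sigma=0$, when the condensate holds almost all the mass, was studied by Kierkels and Vel\'azquez \cite{KV15,KV16} by means of a quadratic approximation of \eqref{eq:main}. They constructed self-similar solutions, and they showed that in this approximation condensation is instantaneous. The approximation presupposes a condensate. Here we ask how the full equation creates one from a bounded spectrum.\\

The physical literature gives a definite answer, based on asymptotic arguments and simulations (cf.~\cite{JPR06}, \cite{LLPR01}, \cite{ST97}, \cite{SGMN21}, \cite{S91}, and the review \cite{S10}). The solution should blow up at a time $T$ in the form $(T-t)^{-\alpha}F(x/(T-t)^\beta)$, leaving a singularity $f(T,x)\approx x^{-\nu}$. A condensate of mass $n(t)\approx(t-T)^\gamma$ should then appear at once. Scaling gives
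\begin{equation}\label{eq:exponents}
\alpha(\nu)=\frac{\nu}{2(\nu-1)},\qquad\beta(\nu)=\frac1{2(\nu-1)},\qquad\gamma(\nu)=\frac{3-2\nu}{4(\nu-1)},
\end{equation}
but leaves $\nu$ undetermined; numerically $\nu\approx1.23$. Whatever the value of $\nu$, the scenario predicts that $\sup_xxf(t,x)\approx(T-t)^{-1/2}$.

The rigorous theory shows that singularities and condensates occur. Escobedo and Vel\'azquez proved blow-up and condensation in finite time for classes of data, for $\sigma=0$ in \cite{EV15b} and for $\sigma=1$ in \cite{EV15a}, and in the latter case at all temperatures below the critical one in \cite{EV14}. Condensation of measure solutions was proved by Lu \cite{L13,L14}; see \cite{LL26a,LL26b} and \cite{StT24} for other kernels and dispersion relations. These results say little about the singularity itself. In particular, it is pointed out in \cite{EV15a} that the condensate is only shown to appear at some time not earlier than $T$. The closest work on the rate is that of Bandyopadhyay and Vel\'azquez \cite{BV15}, who showed for $\sigma=1$ that $f$ remains bounded as long as $xf$ does, and who bounded the blow-up rate from below. We know of no earlier bound from above.

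We prove the predicted rate for $\sup_xxf$, the absence of a condensate at time $T$, and its presence immediately afterwards. We also bound $\sup_xf(t,x)$, $f(T,x)$ and $n(t)$ from both sides by the predicted power laws, with $\nu$ replaced by absolute constants $1<\nu_-<\nu_+<\frac32$. No assumption is made on the size or the shape of the data. We do not prove convergence to a self-similar profile, and we do not determine $\nu$.

\subsection{Preliminary definitions and notation}
Functions of the frequency are extended by zero to the negative half-line. Integrals without limits are over all values of the variables, and we omit differentials where no confusion can arise. The maximum and minimum of two numbers are written $a\vee b$ and $a\wedge b$, and
\[
\Delta^2_\eta\varphi(x)=\varphi(x+\eta)+\varphi(x-\eta)-2\varphi(x).
\]
The letters $c,C$ denote positive absolute constants, unless a dependence is indicated. The letter $K$ denotes constants that may depend on the solution. All may change from line to line.

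\begin{df}
For $u\in L^1(\mathbb R)$ let $[u]=\sup_{h>0}h^{-1/2}\|u(\cdot+h)-u\|_{L^1(\mathbb R)}$. Given a nonzero $f\geq0$, with $g=\sqrt xf$ integrable, we set
\begin{gather*}
N(r)=\int_0^rg,\qquad A_r=\frac1{\sqrt r}\int e^{-x/r}g(x)\dd x,\qquad A=\sup_{r>0}A_r,\\
B=\|xf\|_\infty,\qquad H=\|f\|_\infty,\qquad S=[g],\qquad L=\log(2+B/A).
\end{gather*}
If $f$ depends on time we write $N(t,r)$, $A(t)$, and so on.
\end{df}

We have $\sqrt rA_r=\int_0^\infty e^{-s}N(rs)\dd s$ and
\begin{equation}\label{eq:interval}
\int_x^{x+h}g=\int_{-\infty}^x\big(g(y+h)-g(y)\big)\dd y\leq S\sqrt h.
\end{equation}
This gives the following inequalities, which we use without comment:
\[
\frac1e\sup_r\frac{N(r)}{\sqrt r}\leq A\leq\sup_r\frac{N(r)}{\sqrt r}\leq S\wedge2B,\qquad\int_r^{2r}f\leq CA.
\]

\begin{rk}
The cubic part of \eqref{eq:main} is invariant under the rescaling
\begin{equation}\label{eq:scaling}
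\tilde f(t,x)=\frac ra\,f\Big(t_0+\frac t{a^2},rx\Big),\qquad a,r>0,
\end{equation}
which divides each of $A$, $B$ and $S$ by $a$. The quantity $A$ measures the strength of the interaction. The ratios $B/A$ and $S/A$ are large if the mass forms narrow peaks.
\end{rk}

\subsection{Notions of solution}
\begin{df}
A nonzero function $f_0\geq0$ is {\em admissible} if $(1+x)f_0$ is bounded, if its mass $M$ and energy $E$ are finite, and if $[\sqrt xf_0]<\infty$.
\end{df}
The last condition holds, for instance, if $\sqrt xf_0$ is integrable and of bounded variation.

\begin{df}\label{df:solution}
A {\em bounded solution} on $[0,T)$ is a measurable function $f\geq0$ with constant mass and energy, bounded on $[0,T']\times(0,\infty)$ for each $T'<T$, such that for almost every $x$ the function $f(\cdot,x)$ is locally absolutely continuous and satisfies \eqref{eq:main}. It {\em blows up} if $T<\infty$ and $\sup_{t<T}H(t)=\infty$. It is {\em maximal} if it blows up or if $T=\infty$.
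\end{df}
For $\sigma=1$ a maximal solution exists if $(1+x)^{3+\varepsilon}f_0$ is bounded for some $\varepsilon>0$ (cf.~\cite[Sec.~3]{EV15a}). For $\sigma=0$ it exists for every admissible $f_0$, since the right hand side of \eqref{eq:main} is then a bounded cubic map on $L^\infty\cap L^1((1+x)\sqrt x\,\dd x)$.

After the blow-up we use the weak solutions with interacting condensate of \cite{EV15b} and \cite{L04}. For $\varphi\in C_c^2([0,\infty))$, not necessarily zero at the origin, let
\begin{align*}
\mathcal K_\varphi(x,y,z)&=\frac{\mu(x,y;z)}{\sqrt{xyz}}\big[\varphi(z)+\varphi(x+y-z)-\varphi(x)-\varphi(y)\big],\\
\mathcal J_\varphi(x,y)&=\frac12\int_0^{x+y}\mathcal K_\varphi(x,y,z)\sqrt z\,\dd z.
\end{align*}
The function $\mathcal K_\varphi$ is bounded, and it is understood to be extended by continuity to $[0,\infty)^3$ (cf.~\cite[Lm.~2.5]{EV15b}, \cite{L04}).

\begin{df}
Let $f$ blow up at time $T$. A {\em weak continuation} of $f$ is a family $(g(t))_{t\geq0}$ of nonnegative measures on $[0,\infty)$, with mass $M$ and energy at most $E$, that equals $\sqrt xf\,\dd x$ for $t<T$ and has the following property. For each $\varphi\in C_c^2([0,\infty))$ the function $t\mapsto\int\varphi\,\dd g(t)$ is locally absolutely continuous, and
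\[
\frac{\dd}{\dd t}\int\varphi\,\dd g=\iiint\mathcal K_\varphi\,\dd g^{\otimes3}+\sigma\iint\mathcal J_\varphi\,\dd g^{\otimes2}.
\]
The mass of its condensate is $n(t)=g(t,\{0\})$.
\end{df}
By Theorem \ref{tm:singularity} below the solution has a limit at time $T$. The global existence theorems of \cite{EV15b} and \cite{L04} therefore provide weak continuations. We do not need them to be unique.

\subsection{Statement of main results}
From now on $\sigma\in\{0,1\}$, and $f$ is a maximal bounded solution on $[0,T)$ with admissible initial datum. Section \ref{sec:jump} contains a reformulation of \eqref{eq:main} and the basic estimates. In Section \ref{sec:rate} we show that every blow-up is of type I, that is, it has the self-similar rate.

\begin{tm}[Blow-up rate]\label{tm:rate}
If $\sigma=0$, then $T<\infty$. For either value of $\sigma$, if $T<\infty$, then for all $t$ sufficiently close to $T$,
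\begin{equation}\label{eq:rate}
\frac c{\sqrt{T-t}}\leq\|xf(t,\cdot)\|_\infty\leq\frac C{\sqrt{T-t}}.
\end{equation}
The same bounds hold for $A(t)$ and $S(t)$. The constants $c$ and $C$ do not depend on the solution.
\end{tm}

The substance of \eqref{eq:rate} is the upper bound; the lower bound is of the kind obtained in \cite{BV15}. In Sections \ref{sec:singularity} and \ref{sec:condensate} we deduce the next two results, in which $\alpha$ and $\gamma$ are the functions in \eqref{eq:exponents}.

\begin{tm}[The singularity]\label{tm:singularity}
There exist absolute constants $1<\nu_-<\nu_+<\frac32$ such that, if $T<\infty$, then
\begin{equation}\label{eq:Hbounds}
K^{-1}(T-t)^{-\alpha(\nu_+)}\leq\|f(t,\cdot)\|_\infty\leq K(T-t)^{-\alpha(\nu_-)}\quad\text{for all }t\in[0,T).
\end{equation}
As $t\to T$, the solution converges almost everywhere and in $L^1(\sqrt x\,\dd x)$ to a function $f(T,\cdot)$, and
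\begin{equation}\label{eq:profile}
K^{-1}x^{-\nu_-}\leq f(T,x)\leq Kx^{-\nu_+}\quad\text{for almost all }x\in(0,K^{-1}).
\end{equation}
\end{tm}

\begin{tm}[Onset of condensation]\label{tm:onset}
If $T<\infty$, then every weak continuation has $n(t)=0$ for $t\leq T$ and $n(t)>0$ for $t>T$. Moreover, the constants $\nu_\pm$ can be chosen such that
\begin{equation}\label{eq:onset}
K^{-1}s^{\gamma(\nu_-)}\leq n(T+s)\leq Ks^{\gamma(\nu_+)}\quad\text{for all }s\in(0,1].
\end{equation}
\end{tm}

The obstacle to Theorem \ref{tm:rate} is that every Dirac mass is stationary for the cubic terms. A solution could thus be very concentrated and yet evolve slowly. This happens for the pulsating measure solutions of \cite{EV15b}, which never condense.

We exclude such behaviour with two estimates. First, we write the cubic terms as a jump process. This shows that $S$ grows at a rate of at most about $A^3$, rather than $A^2S$, so that the ratio $S/A$ has a short memory when $A$ grows. Second, we show that a narrow peak can delay the growth of $A$ only for a time that is logarithmic in $B/A$. Together these force $S/A$ and $B/A$ below an absolute constant.

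The jump form extends the particle interpretation of the quadratic equation in \cite{KV15}, and it contains the monotonicity formula for convex test functions of \cite{L13} and \cite{EV15a}. The lower bound in \eqref{eq:profile} uses a nondegeneracy argument in the spirit of \cite{GK89}. The proof of Theorem \ref{tm:onset} follows the plan of \cite[Sec.~3.2]{KV15}, with a logarithmic growth estimate of the type used in \cite{L14} and \cite{LL26a}.

\section{Structure of the collision operator}\label{sec:jump}
\subsection{Reformulation as a jump process}
For $x,y,z>0$ we define
\[
\kappa(x,y,z)=\mu(x,y;z)+\mu(x,z;y)-\mu(y,z;x),\qquad k=\frac\kappa{\sqrt x},\qquad\eta=|y-z|.
\]
These functions are symmetric in $y$ and $z$. Evaluating the minima for $y\leq z$ gives
\begin{equation}\label{eq:kappa}
\kappa(x,y,z)=\begin{cases}\sqrt{(x-\eta)_+}&\text{if }x\leq z,\\2\sqrt y-\sqrt{(y+z-x)_+}&\text{if }x\geq z.\end{cases}
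\end{equation}
In particular $\kappa$ is nondecreasing in $x$, and
\begin{equation}\label{eq:kbound}
k=0\text{ if }\eta\geq x,\qquad0\leq k\leq2\big(1\wedge\sqrt{y/x}\big)\text{ if }y\leq z.
\end{equation}

\begin{lm}\label{lm:jump}
Equation \eqref{eq:main} reads $\partial_tf=G-\Lambda f+\sigma(P-\Gamma f)$, where
\begin{align*}
G(x)&=\frac1{\sqrt x}\iint\mu(y,z;x)f(y)f(z)f(w),&\Lambda(x)&=\iint k(x,y,z)f(y)f(z),\\
P(x)&=\frac1{\sqrt x}\iint\mu(y,z;x)f(y)f(z),&\Gamma(x)&=\int q(x,y)g(y)\dd y,
\end{align*}
and $q(x,y)=(xy)^{-1/2}\int\mu(x,y;z)\dd z=\sqrt{x\vee y}+\frac{x\wedge y}{3\sqrt{x\vee y}}$. For bounded $\varphi$,
\begin{equation}\label{eq:jump}
\int\varphi\sqrt x\,(G-\Lambda f)=\frac12\iiint k(x,y,z)\,\Delta^2_\eta\varphi(x)\,g(x)f(y)f(z).
\end{equation}
For $\varphi\in C_c^2([0,\infty))$, the functions $\mathcal K_\varphi$ and $k\,\Delta^2_\eta\varphi(x)/(2\sqrt{yz})$ have the same symmetrization on $(0,\infty)^3$.
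\end{lm}
\begin{proof}
The first claim follows by taking $w$ as a variable of integration in the terms of \eqref{eq:main} that contain $f(x)f(w)$. Changing variables and relabelling, we also have
\[
\int\varphi\sqrt x\,G=\iiint\mu(x,y;z)\,\varphi(x+y-z)f(x)f(y)f(z).
\]
The difference $\kappa(x,y,z)-\mu(x,y;z)$ is antisymmetric in $x$ and $y$, so $\mu$ may be replaced here by $\kappa$. Symmetrizing in $y$ and $z$ gives \eqref{eq:jump}. The same permutations, applied to the integrands, give the last claim, because $\mu(x,y;z)[\varphi(x)+\varphi(y)-\varphi(z)]$ has the same symmetrization as $\kappa(x,y,z)\varphi(x)$.
\end{proof}

\begin{rk}
According to \eqref{eq:jump}, a particle at $x$ meets pairs $(y,z)$ at the nonnegative rate $kf(y)f(z)$, and it then moves to $x+\eta$ or to $x-\eta$ with equal probability. The length of the jump does not depend on $x$. This will allow us to compare $g$ with its translates.
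\end{rk}

If $\varphi$ is bounded and Lipschitz and $\varphi_r=\varphi(\cdot/r)$, then $|\Delta^2_\eta\varphi_r|\leq C_\varphi(1\wedge\eta/r)$. Since $\eta\leq x\wedge z$ wherever $y\leq z$ and $k\neq0$, it follows from \eqref{eq:kbound} that
\begin{equation}\label{eq:kernel}
\frac{k\,|\Delta^2_\eta\varphi_r(x)|}{\sqrt{yz}}\leq\frac{C_\varphi}{\sqrt{(x\vee r)(z\vee r)}}\quad\text{for }y\leq z.
\end{equation}

\subsection{Basic estimates}
We start with the quadratic terms, which will always be of lower order.

\begin{lm}\label{lm:classical}
We have $\|xP\|_\infty+[\sqrt xP]\leq CM^2$ and $P\leq\|f\|_1^2\leq CM^{4/3}H^{2/3}$. For $x,h>0$ we have $\Gamma(x)\leq\sqrt{ME}+M\sqrt x$ and $|\Gamma(x+h)-\Gamma(x)|\leq M\sqrt h$. Consequently,
\begin{equation}\label{eq:classicalA}
\frac1{\sqrt r}\int e^{-x/r}\big(\sqrt xP+\Gamma g\big)\leq C\big(M^2+A\sqrt{ME}\big)\quad\text{for all }r>0.
\end{equation}
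\end{lm}
\begin{proof}
For $y\leq z$ the function $\mu(y,z;\cdot)$ is unimodal, at most $\sqrt y$, and supported in $[0,2z]$. Hence both $\sqrt x\,\mu(y,z;x)$ and $[\mu(y,z;\cdot)]$ are at most $C\sqrt{yz}$, which gives the first bound. For the second we use $\mu\leq\sqrt x$ and optimize in $\|f\|_1\leq Hr+M/\sqrt r$. The bounds on $\Gamma$ follow from $q(0,y)=\sqrt y$ and $0\leq\partial_xq\leq1/(2\sqrt x)$.
\end{proof}

For the cubic terms we introduce, for $x>0$ and $j\in\mathbb Z$,
\begin{gather*}
d_j(x)=\int_{2^{j-1}x}^{2^jx}f\leq CA,\qquad V(x)=\int\frac{g(y)\dd y}{\sqrt{x\vee y}},\qquad\bar f(x)=\|f\|_{L^\infty(x,\infty)},\\
\mathcal I(x)=\iint_{\{u\leq v\}}\big(1\wedge\sqrt{u/x}\big)f(u)f(v).
\end{gather*}

\begin{lm}\label{lm:loss}
We have $\Lambda\leq CA^2L$, and more precisely
\begin{align}
\iint_{\{y\leq z\leq2x\}}kf(y)f(z)&\leq CA\frac{N(2x)}{\sqrt x}\leq CA^2,\label{eq:lowpairs}\\
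\iint_{\{z\geq2x,\ z-x\leq y\leq z\}}f(y)f(z)&\leq C\sum_{j\geq2}d_j(x)\big(A\wedge2^{-j}B\big)\leq CA^2L.\label{eq:highpairs}
\end{align}
Furthermore,
\begin{equation}\label{eq:I}
\Lambda\leq4\mathcal I\leq C(AV+V^2).
\end{equation}
\end{lm}
\begin{proof}
For every $\rho>0$,
\[
\iint_{\{y\leq z\leq\rho\}}\sqrt yf(y)f(z)=\int_0^\rho f(z)N(z)\dd z\leq CAN(\rho).
\]
With \eqref{eq:kbound} this gives \eqref{eq:lowpairs}, and it bounds the part $v\leq x$ of $\mathcal I$ by $CAV$. The rest of $\mathcal I$ is at most $V^2$, so \eqref{eq:I} follows. In \eqref{eq:highpairs} we have $y\geq z/2$, so the integral in $y$ is at most $C(A\wedge Bx/z)$. Finally, the two regions cover the support of $k$ in $\{y\leq z\}$.
\end{proof}

\begin{lm}\label{lm:gain}
For all $x>0$,
\begin{align}
G(x)&\leq6\bar f(x/2)\,\mathcal I(x),&G(x)&\leq CB^2H,\label{eq:gain1}\\
xG(x)&\leq CB\Big(\sum_{j\in\mathbb Z}2^{-|j|/4}d_j(x)\Big)^2,&xG(x)&\leq CS^3L^2.\label{eq:gain2}
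\end{align}
\end{lm}
\begin{proof}
Split the integral defining $G$ according to the six orderings of $y,z,w$, and call the ordered variables $u\leq v\leq s$. In each case $(u,v)$ can be taken as variables of integration, with Jacobian one. Then $s$ equals $u+v-x$ or $x\pm(v-u)$. Also $s\geq x/2$, since $y+z\geq x$. Therefore
\begin{equation}\label{eq:gain0}
G(x)\leq6\iint_{\{u\leq v\}}\big(1\wedge\sqrt{u/x}\big)\,\bar f(v\vee\tfrac x2)f(u)f(v).
\end{equation}
This gives the first bound in \eqref{eq:gain1}. The second follows by inserting the bound $H\wedge B/y$ for both $f(y)$ and $\bar f(y)$, and rescaling by $B/H$.

Let $G_{ij}$, for $i\leq j$, be the contribution to $G(x)$ of $u\in(2^{i-1}x,2^ix]$ and $v\in(2^{j-1}x,2^jx]$. As in \eqref{eq:gain0},
\begin{equation}\label{eq:block}
xG_{ij}\leq CB(1\wedge2^{i/2})(1\wedge2^{-j})d_id_j\leq CB\,2^{-(|i|+|j|)/4}d_id_j,
\end{equation}
which gives the first bound in \eqref{eq:gain2}.

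For the last bound, let $g_h(y)=\frac1h\int_y^{y+h}g$. Then $\|g-g_h\|_1\leq S\sqrt h$, and $g_h\leq S/\sqrt h$ by \eqref{eq:interval}. The integral of $g$ over any set of measure $h$ is thus at most $2S\sqrt h$. Hence the decreasing rearrangement of $g$ satisfies $g^*(h)\leq2S/\sqrt h$, and $\|g\|_{L^{3/2}(I)}\leq CS|I|^{1/6}$ for every interval $I$.

Now the integrand of $xG_{ij}$ is at most $C(2^jx)^{-1/2}g(u)g(v)g(s)$. In each of the six cases, each of $u,v,s$ ranges over an interval of length at most $2^{j+1}x$. Young's inequality for three functions in $L^{3/2}$ gives $xG_{ij}\leq CS^3$. Together with \eqref{eq:block} and $A\leq S$ we obtain
\[
xG(x)\leq CS^3\sum_{i,j\in\mathbb Z}\Big(1\wedge\frac BA2^{-(|i|+|j|)/4}\Big)\leq CS^3L^2.\qedhere
\]
\end{proof}

\begin{lm}\label{lm:local}
On $[0,T)$ the function $B$ is locally bounded, and $A$ is continuous and at least $Me^{-E/M}$. For $0\leq t_0\leq t<T$,
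\begin{align}
B(t)&\leq B(t_0)+C\int_{t_0}^t\big(S^3L^2+\sigma M^2\big),\label{eq:Bgrowth}\\
H(t)&\leq H(t_0)+\int_{t_0}^t\big(CB^2H+KH^{2/3}\big).\label{eq:Hgrowth}
\end{align}
In particular, if $T<\infty$, then $B$ is unbounded on $[0,T)$.
\end{lm}
\begin{proof}
We use $\partial_tf\leq G+\sigma P$. By \eqref{eq:gain1}, $G(x)\leq C\|f\|_1^2\bar f(x/2)$. Gronwall's lemma then bounds $\|(x\wedge R)f\|_\infty$ locally in time, uniformly in $R$. So $B$ is locally bounded, and by Lemmas \ref{lm:classical}--\ref{lm:gain} so is $\sup_r|\partial_tA_r|$. Hence $A$ is continuous. Jensen's inequality gives $A_1\geq Me^{-E/M}$. Inequalities \eqref{eq:Bgrowth} and \eqref{eq:Hgrowth} follow from Lemmas \ref{lm:classical} and \ref{lm:gain}, and the last claim follows from \eqref{eq:Hgrowth} and maximality.
\end{proof}

\section{The blow-up rate}\label{sec:rate}
In this section we prove Theorem \ref{tm:rate}. The first two subsections contain the two estimates announced in the introduction.

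\subsection{An estimate for the translates of $g$}
The important feature of the next result is that $S$ does not occur under the integral.

\begin{pr}\label{pr:translation}
For $0\leq t_0\leq t<T$,
\begin{equation}\label{eq:Sgrowth}
S(t)\leq S(t_0)+C\int_{t_0}^t\big(A^3L^2+\sigma M^2\big).
\end{equation}
\end{pr}
\begin{proof}
By \eqref{eq:jump}, and since $k=0$ for $x\leq\eta$, we have on the whole real line
\[
\partial_tg=\frac12\iint\Delta^2_\eta\big[k(\cdot,y,z)g\big]f(y)f(z)\dd y\dd z+\sigma\big(\sqrt xP-\Gamma g\big).
\]
All terms are bounded in $L^1(\mathbb R)$, locally in time. Fix $h>0$, denote the translation $x\mapsto x+h$ by a superscript $h$, and let $u=g^h-g$. In the equation for $u$ we write
\[
(kg)^h-kg=k^hu+(k^h-k)g,\qquad(\Gamma g)^h-\Gamma g=\Gamma^hu+(\Gamma^h-\Gamma)g.
\]
As $k^h\geq0$, we have $\int\operatorname{sgn}(u)\,\Delta^2_\eta[k^hu]\leq0$. The term $\Gamma^hu$ also has a good sign. With Lemma \ref{lm:classical} we find
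\[
\frac{\dd}{\dd t}\|u\|_1\leq2\int\Omega g+C\sigma M^2\sqrt h,\qquad\Omega(x)=\iint|k^h-k|f(y)f(z).
\]
It remains to show that $\int\Omega g\leq CA^3L^2\sqrt h$.

Since $\Omega\leq\Lambda^h+\Lambda\leq CA^2L$, the region $x\leq h$ contributes at most $CA^3L\sqrt h$. For $x>h$ let $\lambda=\sqrt x\Lambda$. The monotonicity of $\kappa$ shows that $\lambda$ is nondecreasing and that
\[
\Omega g\leq(\lambda^h-\lambda)f+\frac h{2x}\Lambda g.
\]
The integral of the last term over $(h,\infty)$ is again at most $CA^3L\sqrt h$. We split the integral of the first term at $Rh$, where $R=(2+B/A)^2=e^{2L}$.

Let $h<x\leq Rh$ and $y\leq z$. By \eqref{eq:kappa}, $\kappa^h-\kappa\leq2\sqrt{h\wedge y}$, and this difference vanishes unless $z\geq x/2$ and $\eta\leq2x$. The pairs with $z\geq4x$ contribute at most $CA^2L\sqrt h$ to $\lambda^h-\lambda$, by \eqref{eq:highpairs} at the point $2x$. The others contribute at most
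\[
C\int_{x/2}^{4x}f(z)\dd z\int_0^{4x}\sqrt{h\wedge y}\,f(y)\dd y\leq CA^2\sqrt h\log\frac{2x}h\leq CA^2L\sqrt h.
\]
Since $\int_h^{Rh}f\leq CAL$, it follows that $\int_h^{Rh}(\lambda^h-\lambda)f\leq CA^3L^2\sqrt h$.

For $\rho\geq Rh$ we use instead $f\leq B/x$ and the monotonicity of $\lambda$:
\[
\int_\rho^{2\rho}(\lambda^h-\lambda)f\leq\frac B\rho\,h\,\lambda(3\rho)\leq\frac{CBA^2Lh}{\sqrt\rho}.
\]
The sum over $\rho=2^jRh$, $j\geq0$, is at most $CBA^2L\sqrt{h/R}\leq CA^3L\sqrt h$.
\end{proof}

\subsection{The time needed for $A$ to grow}
The goal of this subsection is the following result.

\begin{pr}\label{pr:growth}
There exist absolute constants $\delta,c_*\in(0,\frac12)$ and $C_*\geq1$ with the following property. Let $0\leq t_0<t_1<T$ and $a=A(t_0)$. Suppose that $A\leq(1+\delta)a$ on $[t_0,t_1]$, and that
\begin{equation}\label{eq:large}
\sigma\big(M^2+a\sqrt{ME}\big)L(t_0)\leq c_*a^3.
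\end{equation}
Then $t_1-t_0<C_*L(t_0)/a^2$, and $A\geq a/2$ on $[t_0,t_1]$.
\end{pr}

We first show that if $A_1$ grows slowly, then the cubic terms nearly close on each Fourier mode of $e^{-x}g$, much as they do for Maxwellian molecules. Time plays no role in this lemma.

\begin{lm}\label{lm:fourier}
Let $f\geq0$ be any bounded function of finite mass with $A\leq2$ and $A_1\geq\frac12$. For $\zeta\in\mathbb R$ set
\[
p(\zeta)=\int e^{(i\zeta-1)x}g,\qquad D(\zeta)=\int e^{(i\zeta-1)x}\sqrt x\,(G-\Lambda f).
\]
Then $D(0)\geq0$ and $|D(\zeta)|\leq C(1+D(0))$. There is an absolute constant $\theta\in(0,1)$ such that, if $D(0)\leq\theta$, then for some $b\geq1$ and all $\zeta$,
\begin{equation}\label{eq:closure}
\Big|D(\zeta)+b\big(p(0)^2-|p(\zeta)|^2\big)p(\zeta)\Big|\leq\frac1{100}.
\end{equation}
\end{lm}
\begin{proof}
Let $\psi=e^{-x}g$, which we also regard as a measure. As $A\leq2$, these measures are uniformly tight in $(0,\infty)$. Fix an absolute $R\geq1$ such that $\psi$ has mass at most $\frac18$ outside $[1/R,R]$. Let $\Pi$ be the measure with density $\psi(x)k(x,y,z)f(y)f(z)$. By \eqref{eq:jump},
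\begin{equation}\label{eq:D}
D(\zeta)=\int e^{i\zeta x}\big[\cosh((1-i\zeta)\eta)-1\big]\dd\Pi,\qquad D(0)=\int(\cosh\eta-1)\dd\Pi\geq0.
\end{equation}
In estimating $\Pi$ we may restrict ourselves to $y\leq z$. Let $\varepsilon\in(0,\frac12]$.\\

{\em Step 1: the mass of $\Pi$.} Clearly $\Pi(\eta\geq\varepsilon)\leq C_\varepsilon D(0)$. On the set $\{\eta<\varepsilon,\ y\geq x+\varepsilon\}$ the density of $\Pi$ is at most $e^{-x}\sqrt xf(x)f(y)f(z)$. At the permuted point $(z,x,y)$ we have $\kappa\geq\sqrt x$, so there the integrand of $D(0)$ is at least
\[
e^{-z}\big(\cosh(y-x)-1\big)\sqrt xf(x)f(y)f(z)\geq c_\varepsilon e^{-x}\sqrt xf(x)f(y)f(z).
\]
Hence this set also has measure at most $C_\varepsilon D(0)$.

What remains is contained in $U=\{y\leq z\leq x+1\}$. For fixed $x$, the integral of $kf(y)f(z)$ over this region is at most $C\log(2+1/x)$. Indeed, we use \eqref{eq:lowpairs} for $z\leq2x$, and only $O(\log(2+1/x))$ of the dyadic terms in \eqref{eq:highpairs} occur. Since $N(r)\leq C\sqrt r$, the Cauchy--Schwarz inequality gives
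\begin{equation}\label{eq:U}
\Pi\big(U\cap\{x\in X\}\big)\leq C\psi(X)^{1/2}\quad\text{for every Borel set }X.
\end{equation}
Taking $\varepsilon=\frac12$ we obtain $\|\Pi\|\leq C(1+D(0))$, where $\|\cdot\|$ is the total variation. The first claim follows, because $|D(\zeta)|\leq D(0)+2\|\Pi\|$.\\

{\em Step 2: concentration of $\psi$.} Let now $\varepsilon$ be small. Choose an integer $m=m(\varepsilon)$ with $\psi((m\varepsilon,\infty))\leq\varepsilon/2$, and divide $(0,m\varepsilon]$ into $m$ intervals of length $\varepsilon$. Call an interval heavy if its $\psi$-measure is at least $\varepsilon/(2m)$.

Suppose that two heavy intervals are not adjacent. Take $y$ in the lower one and $z\leq x$ in the upper one. Then $\eta\geq\varepsilon$ and $\kappa\geq\sqrt y$, so the density of $\Pi$ is at least $c_\varepsilon\psi(x)\psi(y)\psi(z)$. It follows that $D(0)\geq c_\varepsilon$. Thus, if $D(0)$ is small enough in terms of $\varepsilon$, there is an interval $I$ of length $2\varepsilon$ with $\psi(I^c)\leq\varepsilon$. It must meet $[1/R,R]$, so $I\subset[1/(2R),2R]$.\\

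{\em Step 3: factorization of $\Pi$.} By \eqref{eq:U}, $\Pi(U\cap\{x\notin I\})\leq C\sqrt\varepsilon$. On $U\cap\{x\in I\}$ we have $k\leq C\sqrt y$ and $z\leq2R+1$. The part of this set where $z\notin I$ has measure at most $C\int_{(0,2R+1)\setminus I}fN\leq C\varepsilon$. The part where $z\in I$ and $y\notin I$ has measure at most $C\varepsilon$ as well.

On $I^3$ we have $k=1+O(\varepsilon)$ by \eqref{eq:kappa}. If $x_0$ is the midpoint of $I$ and $b=e^{2x_0}/x_0\in[1,C]$, then on $I^3$ also $f(y)f(z)=b(1+O(\varepsilon))\psi(y)\psi(z)$. Altogether,
\[
\|\Pi-b\,\psi^{\otimes3}\|\leq C\sqrt\varepsilon+C_\varepsilon D(0).
\]
Moreover, for all $\zeta$,
\[
|\cosh((1-i\zeta)\eta)-\cos\zeta\eta|\leq e^\eta-1\leq2\varepsilon+C_\varepsilon(\cosh\eta-1).
\]
By \eqref{eq:D}, $D(\zeta)$ therefore differs by at most $C\sqrt\varepsilon+C_\varepsilon D(0)$ from
\[
b\int e^{i\zeta x}\big[\cos\zeta(y-z)-1\big]\dd\psi^{\otimes3}=b\,p(\zeta)\big(|p(\zeta)|^2-p(0)^2\big).
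\]
We obtain \eqref{eq:closure} by fixing first $\varepsilon$ and then $\theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:growth}]
The constants will be fixed in the order $C_*,\delta,c_*$, with $\delta\leq\frac1{200}$. By decreasing $t_1$ if necessary, it suffices to prove the claims when $\tau:=a^2(t_1-t_0)\leq C_*L(t_0)$.

Since $A_r\leq CHr\wedge Mr^{-1/2}$, there is an $r$ with $A_r(t_0)=a$. We apply the rescaling \eqref{eq:scaling}, drop the tildes, and use the notation of Lemma \ref{lm:fourier} at each time $t\in[0,\tau]$. Thus $A\leq1+\delta$ and $p(0,0)=1$. By \eqref{eq:classicalA} and \eqref{eq:large},
\[
|\partial_tp(t,\zeta)-D(t,\zeta)|\leq e_0,\qquad\text{with }e_0\tau\leq Cc_*C_*\leq\delta,
\]
if $c_*$ is small. As $D(t,0)\geq0$ by \eqref{eq:jump}, it follows that
\[
1-\delta\leq p(t,0)\leq1+\delta,\qquad\int_0^\tau D(t,0)\dd t\leq2\delta.
\]
This proves the lower bound on $A$. It also shows that the times at which $D(t,0)>\theta$ have measure at most $2\delta/\theta$.

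If $0.5\leq|p(t,\zeta)|\leq0.95$, then $(p(t,0)^2-|p(t,\zeta)|^2)|p(t,\zeta)|\geq0.08$. In this range Lemma \ref{lm:fourier} therefore gives
\[
\partial_t|p(t,\zeta)|\leq-\frac1{20}+e_1(t),\qquad\text{with }e_1\geq0\text{ and }\int_0^\tau e_1\leq\frac{C\delta}\theta\leq\frac1{40},
\]
if $\delta$ is small. Consequently, if $|p(t,\zeta)|\leq0.9$ and $t+10\leq\tau$, then $|p(t',\zeta)|\leq\frac12$ for some $t'\in[t,t+10]$.

Next we use the doubling inequality for characteristic functions. Since $1-\cos2s\leq4(1-\cos s)$ and
\[
p(t,0)-|p(t,\zeta)|=\min_{s\in\mathbb R}\int\big(1-\cos(\zeta x-s)\big)\psi(t,x)\dd x,
\]
we have $|p(t,\zeta/2)|\leq\frac34p(t,0)+\frac14|p(t,\zeta)|$. Combining the two facts, we find for $t+10\leq\tau$ that
\begin{equation}\label{eq:halving}
|p(t,\zeta)|\leq\tfrac12\quad\Rightarrow\quad|p(t',\zeta/2)|\leq\tfrac12\text{ for some }t'\in[t,t+10].
\end{equation}

At time zero, the restriction of $\psi$ to $(1/R,\infty)$ is bounded by $\sqrt RB(0)$, so its squared $L^2$-norm is at most $CB(0)$. By Plancherel's theorem its Fourier transform has modulus at most $\frac14$ at some $\zeta_0\in[0,CB(0)]$. Hence $|p(0,\zeta_0)|\leq\frac12$. On the other hand,
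\[
|p(t,\zeta)|\geq p(t,0)-|\zeta|\int x\psi>\tfrac12\quad\text{for }|\zeta|\leq c\text{ and all }t\in[0,\tau].
\]
Starting from $\zeta_0$, we can thus apply \eqref{eq:halving} at most $C\log(2+B(0))$ times. In the original variables this says that $\tau\leq CL(t_0)$, where $C$ does not depend on $C_*,\delta,c_*$. We take $C_*$ larger than this constant.
\end{proof}

\subsection{End of the proof of Theorem \ref{tm:rate}}
\begin{proof}[Proof of Theorem \ref{tm:rate}]
We assume that $\sigma=0$ or that $T<\infty$. Define
\[
Y=\Big(\frac{S^4}{A^4}+\frac BA\Big)^{1/5}\geq1,
\]
which is finite on $[0,T)$ by Proposition \ref{pr:translation} and Lemma \ref{lm:local}. Note that $L\leq C\log(2Y)$. Given $t_0$, we write $S^*(t)$ and $B^*(t)$ for the right hand sides of \eqref{eq:Sgrowth} and \eqref{eq:Bgrowth}.\\

{\em Step 1: one increment of $A$.} Suppose that \eqref{eq:large} holds at $t_0$, with $a=A(t_0)$. Let $t_1$ be the first later time at which $A=(1+\delta)a$, or $t_1=T$ if there is none. By Proposition \ref{pr:growth}, $a/2\leq A\leq2a$ on $[t_0,t_1)$, and
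\begin{equation}\label{eq:duration}
t_1-t_0\leq Ca^{-2}\log(2Y(t_0)).
\end{equation}
On this interval $Z=(S^*/a)^4+B^*/a$ satisfies $Z\geq1$ and $L\leq\log(2+2Z)$. As $\sigma M^2\leq a^3$ by \eqref{eq:large}, we obtain
\[
Z'\leq Ca^2Z^{3/4}\log^2(2+2Z)\leq Ca^2Z^{4/5}.
\]
With \eqref{eq:duration} this gives $Z^{1/5}\leq Y(t_0)+C\log(2Y(t_0))$. In particular $t_1$ is finite and $B$ is bounded on $[t_0,t_1)$, so $t_1<T$ by Lemma \ref{lm:local}. Moreover, $Y\leq CY(t_0)$ on $[t_0,t_1]$, and
\begin{equation}\label{eq:contraction}
Y(t_1)\leq(1+\delta)^{-1/5}\big(Y(t_0)+C\log(2Y(t_0))\big)\leq(1-c)Y(t_0)+C.
\end{equation}

{\em Step 2: the starting time.} If $\sigma=0$, then \eqref{eq:large} always holds and we take $t_0=0$. If $\sigma=1$, we claim that $A^2/\log(2Y)$ is unbounded on $[0,T)$. Suppose not, and let $Z=2+(S^*)^4+B^*$, with $S^*$ and $B^*$ based at time zero. As $A$ is bounded from below, we then have $A^2+L\leq K\log Z$. Hence $Z'\leq KZ^{3/4}\log^4Z\leq KZ$. So $B$ is bounded, which contradicts Lemma \ref{lm:local}.

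We can therefore choose $t_0$ with $A(t_0)^2\geq K_0\log(2Y(t_0))$, where $K_0$ is as large as we wish in terms of $M$ and $E$.\\

{\em Step 3: iteration.} Repeating Step 1 we obtain times $t_j$ with $A(t_j)=(1+\delta)^jA(t_0)$. By \eqref{eq:contraction},
\begin{equation}\label{eq:Yj}
Y(t_j)\leq(1-c)^jY(t_0)+C.
\end{equation}
In particular $L(t_j)\leq C\log(2Y(t_0))$. If $K_0$ is large, \eqref{eq:large} thus holds at each $t_j$, and the construction never stops. As $A$ is locally bounded, $t_j\to T$. By \eqref{eq:duration} the increments $t_{j+1}-t_j$ are summable, so $T<\infty$.

For large $j$, \eqref{eq:Yj} gives $Y\leq C$ on $[t_j,T)$, and then \eqref{eq:duration} gives $T-t_j\leq CA(t_j)^{-2}$. Hence, for $t$ close to $T$,
\[
B(t)+S(t)\leq CA(t)\leq C(T-t)^{-1/2}.
\]
For such $t$ the three quantities $A,B,S$ are comparable and tend to infinity. So \eqref{eq:Bgrowth} yields $B(t')\leq B(t)+C\int_t^{t'}B^3$ for $t\leq t'<T$. Comparison with the corresponding differential equation shows that $B(t)^2(T-t)\geq c$, which completes the proof.
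\end{proof}

\section{The singularity at the blow-up time}\label{sec:singularity}
For the rest of the paper $T<\infty$. By Theorem \ref{tm:rate} and \eqref{eq:Hgrowth} there is an absolute constant $\alpha_1\geq2$ such that
\begin{equation}\label{eq:Hupper}
H(t)\leq K(T-t)^{-\alpha_1}\quad\text{for all }t\in[0,T).
\end{equation}

\subsection{An upper bound, as $x^{-\nu}$ with $\nu<\frac32$}
The blow-up rate prevents mass from crossing a range of frequencies without leaving a fixed fraction of itself behind. This is the idea behind the next result.

\begin{pr}\label{pr:leak}
There is an absolute constant $\vartheta\in(0,\frac18]$ such that $N(t,r)\leq Kr^\vartheta$ for all $t<T$ and $r>0$.
\end{pr}
\begin{proof}
Let $R\geq3$ and $\vartheta\in(0,\frac18]$ be chosen later. The constants $C$ below do not depend on them. Suppose that the bound fails. We take a point $(t_2,r)$ at which $\rho^{-\vartheta}N(t,\rho)$ nearly attains its supremum over $t<T$ and $\rho\geq r_0$, and we let $r_0\to0$. This gives a sequence of points with $r\to0$ such that $m=N(t_2,r)\geq r^\vartheta$ and
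\begin{equation}\label{eq:maximal}
N(t,\rho)\leq(1+\vartheta)m(\rho/r)^\vartheta\quad\text{for all }t<T\text{ and }\rho\geq r.
\end{equation}
Since $m\leq H(t_2)r^{3/2}$, we have $t_2\to T$. Also $r/m^2\to0$.

Let $t_1=t_2-\Theta r/m^2$. For small $r$, Theorem \ref{tm:rate} gives $A(t)\leq C(t_2-t)^{-1/2}$ on $[t_1,t_2)$. We can thus fix an absolute $\Theta$ so large that
\begin{equation}\label{eq:earlier}
N(t_1,3r)\leq Cm/\sqrt\Theta\leq m/4.
\end{equation}

For $x\geq r$ we have $V(x)\leq Cm/\sqrt r$ by \eqref{eq:maximal}. It follows from \eqref{eq:I} and Lemma \ref{lm:classical} that $\int_{t_1}^{t_2}(\Lambda+\Gamma)\dd t\leq C$ for $x\in[r,Rr]$, if $r$ is small. Since the gain terms are nonnegative, $g(t,x)\leq Cg(t_2,x)$ for these $x$ and all $t\in[t_1,t_2]$. By \eqref{eq:maximal}, therefore,
\[
\int_r^{Rr}g(t,x)\dd x\leq C\varepsilon m,\qquad\text{where }\varepsilon=(1+\vartheta)R^\vartheta-1+R^{-1/4}.
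\]
Let $\omega(x)=(1\vee x/r)^{\vartheta-1/2}$. Using \eqref{eq:maximal} on dyadic intervals, we conclude that
\begin{equation}\label{eq:omega}
\int\omega g\leq Cm,\qquad\int_r^\infty\omega g\leq C\varepsilon m\qquad\text{on }[t_1,t_2].
\end{equation}

Now fix a smooth $\varphi$ with values in $[0,1]$, equal to one on $[0,2]$ and to zero on $[3,\infty)$, and use $\varphi_r$ in \eqref{eq:jump}. Triples with $x,y,z\leq r$ do not contribute. For the others we use \eqref{eq:kernel}, and we integrate over $y\leq z$ with \eqref{eq:maximal}. By \eqref{eq:omega} and Lemma \ref{lm:classical},
\begin{align*}
\frac{\dd}{\dd t}\int\varphi_rg&\leq\frac{Cm}r\iint_{\{x\vee z>r\}}\omega(x)\omega(z)g(x)g(z)+CM^2\sqrt r\\
&\leq\frac{C\varepsilon m^3}r+CM^2\sqrt r.
\end{align*}
Integrating over $[t_1,t_2]$ and using \eqref{eq:earlier}, we obtain $m\leq m/4+C\varepsilon m+K\sqrt r$. We choose $R$ and then $\vartheta$ such that $C\varepsilon\leq\frac14$. Since $\sqrt r/m\to0$, this is a contradiction.
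\end{proof}

\begin{pr}\label{pr:upper}
Let $s(x)=(x\wedge1)^{1/2-\vartheta}$. Then $xs(x)f(t,x)\leq K$ for all $t<T$ and almost all $x$. As $t\to T$, $f(t,\cdot)$ converges almost everywhere and in $L^1(\sqrt x\,\dd x)$.
\end{pr}
\begin{proof}
Fix $T'<T$ and let $F=\sup_{t\leq T'}\|xsf(t,\cdot)\|_\infty$, which is finite. We have $A+B\leq K(T-t)^{-1/2}$ on $[0,T)$, and $V\leq K/s$ by Proposition \ref{pr:leak}. Thus \eqref{eq:gain1} and \eqref{eq:I} give
\begin{equation}\label{eq:weightedgain}
xsG\leq KF\Big(\frac1{s\sqrt{T-t}}+\frac1{s^2}\Big)\quad\text{for }t\leq T'.
\end{equation}
Let $0<\varepsilon<1\wedge\sqrt T$. If $t\leq T-\varepsilon^2s(x)^2$, then $xsf\leq sB\leq K/\varepsilon$. For later $t\leq T'$ we integrate $\partial_tf\leq G+P$ from the time $T-\varepsilon^2s(x)^2$. We find $F\leq K/\varepsilon+K\varepsilon F$, with $K$ independent of $\varepsilon$ and $T'$. A small $\varepsilon$ gives the bound.

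By \eqref{eq:weightedgain}, $G+\sigma P$ is now integrable over $[0,T)$ for each $x$. Since $f-\int_0^t(G+\sigma P)$ is nonincreasing in time, $f$ converges almost everywhere. The convergence in $L^1(\sqrt x\,\dd x)$ follows by dominated convergence on bounded sets and conservation of energy.
\end{proof}

\subsection{A lower bound, as $x^{-\nu}$ with $\nu>1$}
We prove the following result.

\begin{pr}\label{pr:lower}
With $\vartheta'=1/(4\alpha_1)$ we have $f(T,x)\geq K^{-1}x^{-1-\vartheta'}$ for almost all sufficiently small $x$.
\end{pr}

Let $\varepsilon>0$ be a small constant, to be fixed below, and let $R=\varepsilon^{-4}$. For small $x$ we consider the late times at which the frequencies below $Rx$ take part in the blow-up:
\[
\mathcal A_x=\Big\{t\in[T-x^{1/\alpha_1},T)\ :\ N(t,Rx)\geq\varepsilon\sqrt x\,(T-t)^{-1/2}\Big\}.
\]
This set is compact, since $N\leq M$. We first show that the blow-up cannot skip a scale.

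\begin{lm}\label{lm:noskip}
If $\varepsilon$ is less than an absolute constant, then $\mathcal A_x\neq\emptyset$ for all sufficiently small $x$.
\end{lm}
\begin{proof}
Suppose that $\mathcal A_x=\emptyset$. Let $t_1=T-x^{1/\alpha_1}$ and $b(t)=\sup_{\rho\leq x}N(t,\rho)/\sqrt\rho$. This function is continuous, since $\partial_tf$ is locally bounded. By \eqref{eq:Hupper}, for small $x$,
\[
b(t_1)\leq xH(t_1)\leq K\leq\varepsilon(T-t_1)^{-1/2}.
\]
Consider a time $t\geq t_1$ with $b(t)\leq2\varepsilon(T-t)^{-1/2}$, and let $y\leq x$. Then $d_j(y)\leq C\varepsilon(T-t)^{-1/2}$ if $2^j\leq R$, while $d_j(y)\leq C(T-t)^{-1/2}$ for all $j$. As $R^{-1/4}=\varepsilon$, the first bound in \eqref{eq:gain2} and Lemma \ref{lm:classical} give, for small $x$,
\[
y\big(G(y)+P(y)\big)\leq C\varepsilon^2(T-t)^{-3/2}.
\]
As long as the assumed bound on $b$ holds, we thus have $b(t)\leq(\varepsilon+C\varepsilon^2)(T-t)^{-1/2}$. If $C\varepsilon<1$, the assumed bound therefore holds on all of $[t_1,T)$. But then
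\[
A(t)\leq2\varepsilon(T-t)^{-1/2}+M/\sqrt x.
\]
For small $\varepsilon$ this contradicts the lower bound in Theorem \ref{tm:rate} as $t\to T$.
\end{proof}

The next lemma turns mass into a pointwise lower bound, by the spreading argument that is familiar from the Boltzmann equation.

\begin{lm}\label{lm:spreading}
For almost all sufficiently small $x$ and all $t_*\in\mathcal A_x$,
\[
xf\big(\tfrac12(t_*+T),x\big)\geq c_\varepsilon(T-t_*)^{-1/2}.
\]
\end{lm}
\begin{proof}
In this proof $c$ and $C$ depend on $\varepsilon$. We apply \eqref{eq:scaling} with $t_0=t_*$, $r=x$ and $a=(T-t_*)^{-1/2}$, and we drop the tildes. Then $N(0,R)\geq\varepsilon$, and we must show that $f(\frac12,1)\geq c$.

For $t\in[0,\frac12]$ we have $A+B+S+\Lambda\leq C$ by Theorem \ref{tm:rate} and Lemma \ref{lm:loss}. For small $x$ the rescaled quadratic loss rate is at most one on $[0,R]$. Hence
\begin{equation}\label{eq:duhamel}
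f(t',y)\geq cf(t,y)+c\int_t^{t'}G(s,y)\dd s\quad\text{for }0\leq t\leq t'\leq\tfrac12,\ y\leq R.
\end{equation}
Since $A\leq C$, there is $\rho\in[c,\frac12]$ such that $I=[\rho,R]$ carries mass at least $\varepsilon/2$ at time zero. Let $g_1=g(0,\cdot)\mathbf 1_I$ and
\[
J(y)=\iint g_1(u)g_1(v)g_1(u+v-y)\dd u\dd v.
\]
By \eqref{eq:duhamel}, $G\geq cJ$ on $[0,\frac12]\times I$. Since $\|g_1\|_\infty+\|g_1\|_1+[g_1]\leq C$, we have $|J(y+h)-J(y)|\leq C\sqrt h$. Also $\int Jg_1=\|g_1\ast g_1\|_2^2\geq c$. Therefore $J\geq c$ on a subinterval of $I$ of some length $\ell\geq c$. By \eqref{eq:duhamel}, $f\geq c$ there for $t\in[\frac14,\frac12]$.

Suppose now that $f$ has a positive lower bound on a subinterval $I'\subset I$ of length at least $\ell$. Restricting the three variables in the definition of $G$ to $I'$, we obtain a positive lower bound for $G$ at all points of $I$ within distance $\ell/2$ of $I'$. By \eqref{eq:duhamel} it passes to $f$ after any fixed positive time. Dividing $[\frac14,\frac12]$ into $\lceil2R/\ell\rceil$ equal steps, we reach all of $I$, and in particular the point $y=1$.
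\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:lower}]
Let $x$ be small and $t_*=\max\mathcal A_x$. For $t>t_*$ we have $N(t,Rx)\leq\varepsilon\sqrt x(T-t)^{-1/2}$. Thus \eqref{eq:lowpairs}, \eqref{eq:highpairs} and Theorem \ref{tm:rate} give
\[
\Lambda(t,x)\leq\frac{C(\varepsilon+R^{-1})}{T-t}\leq\frac{C\varepsilon}{T-t}.
\]
We use this for $T-t\geq x$. For $T-t\leq x$ we use \eqref{eq:I} with $V(x)\leq M/\sqrt x$. It follows that
\[
\int_{t_*}^T(\Lambda+\Gamma)(t,x)\dd t\leq C\varepsilon\log(1/x)+K.
\]
Since $T-t_*\leq x^{1/\alpha_1}$, Lemma \ref{lm:spreading} now gives $xf(T,x)\geq K^{-1}c_\varepsilon x^{C\varepsilon-1/(2\alpha_1)}$. Here $C$ does not depend on $\varepsilon$, so we can fix $\varepsilon$ with $C\varepsilon\leq1/(4\alpha_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:singularity}]
In view of \eqref{eq:Hupper} and Propositions \ref{pr:upper} and \ref{pr:lower}, only the lower bound on $H$ is missing. By Theorem \ref{tm:rate}, Lemma \ref{lm:local} and Proposition \ref{pr:leak},
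\[
K^{-1}(T-t)^{-1/2}\leq A\leq\sup_{r>0}\big(Hr\wedge Kr^{\vartheta-1/2}\big)\leq KH^{(1-2\vartheta)/(3-2\vartheta)}.
\]
This says that $H\geq K^{-1}(T-t)^{-\alpha(3/2-\vartheta)}$. The function $\alpha$ is decreasing on $(1,\frac32)$ and tends to infinity at $1$. Hence \eqref{eq:Hbounds} and \eqref{eq:profile} hold for every $\nu_+\in[\frac32-\vartheta,\frac32)$ and every $\nu_-\in(1,1+\vartheta']$ with $\alpha(\nu_-)\geq\alpha_1$.
\end{proof}

\section{Onset of the condensate}\label{sec:condensate}
Let $g$ be any weak continuation. For $\rho\in(0,1]$ we set
\[
\Psi_\rho(t)=\int_{[0,\infty)}(1-x/\rho)_+^3\,\dd g(t),
\]
so that $\Psi_\rho(t)$ decreases to $n(t)$ as $\rho\to0$. The lower bound in the next lemma expresses stimulated scattering towards low frequencies; compare \cite{L14} and \cite{LL26a}.

\begin{lm}\label{lm:stimulated}
For $\rho\in(0,1]$ and almost all $t$,
\[
\Big(\frac c\rho\,g\big(t,(\rho,2\rho]\big)^2-K\Big)\Psi_\rho(t)\leq\Psi_\rho'(t)\leq\frac K\rho,
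\]
where $K$ depends only on $M$ and $E$.
\end{lm}
\begin{proof}
Let $\varphi(x)=(1-x/\rho)_+^3$. We have
\[
-\tfrac12q(x,y)\big(\varphi(x)+\varphi(y)\big)\leq\mathcal J_\varphi(x,y)\leq q(x,y),
\]
so the quadratic term lies between $-K\Psi_\rho$ and $K$.

In the cubic term we replace $\mathcal K_\varphi$ by its symmetrization $\mathcal K^s_\varphi$. By Lemma \ref{lm:jump}, \eqref{eq:kernel} and the convexity of $\varphi$ we have $0\leq\mathcal K^s_\varphi\leq C/\rho$ on $(0,\infty)^3$, and by continuity on $[0,\infty)^3$. This gives the upper bound.

For $0<x<\rho<y\leq z$, direct evaluation gives
\[
3\sqrt{xyz}\,\mathcal K_\varphi^s=\sqrt x\,\varphi(x+\eta)+\sqrt{(x-\eta)_+}\,\big[\varphi(x-\eta)-\varphi(x)\big].
\]
Suppose that $\eta\leq\rho/4$. If $x\leq\rho/2$, the first term is at least $\frac18\sqrt x\varphi(x)$ and the second is nonnegative. If $x\geq\rho/2$, then by convexity the sum is at least $\sqrt{x-\eta}\,\varphi(x)\geq\sqrt{x/2}\,\varphi(x)$. Hence $\mathcal K_\varphi^s\geq\varphi(x)/(24\sqrt{yz})$, and by continuity this also holds for $x=0$. We divide $(\rho,2\rho]$ into four equal intervals and keep only the triples with $y$ and $z$ in the same one. The lower bound then follows from the Cauchy--Schwarz inequality.
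\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:onset}]
By Proposition \ref{pr:upper} and continuity in time, $g(T)=\sqrt xf(T,x)\dd x$. So $n(t)=0$ for $t\leq T$. Propositions \ref{pr:leak} and \ref{pr:lower} give
\begin{equation}\label{eq:PsiT}
K^{-1}\rho^{1/2-\vartheta'}\leq\Psi_\rho(T)\leq K\rho^\vartheta\quad\text{for all }\rho\in(0,1].
\end{equation}
Let $s\in(0,1]$. By Lemma \ref{lm:stimulated}, $n(T+s)\leq K\rho^\vartheta+Ks/\rho$. With $\rho=\sqrt s$ we obtain
\begin{equation}\label{eq:nupper}
n(T+s)\leq Ks^{\vartheta/2}.
\end{equation}

For the lower bound, note first that $e^{Kt}\Psi_\rho(t)$ is nondecreasing, and hence so is $e^{Kt}n(t)$. Dividing the lower bound of Lemma \ref{lm:stimulated} by $\Psi_\rho$, and using \eqref{eq:PsiT} and $\Psi_\rho\leq M$, we find
\[
\int_T^{T+1}g\big(t,(\rho,2\rho]\big)^2\dd t\leq K\rho\log(2/\rho).
\]
We apply the Cauchy--Schwarz inequality in time and sum over $\rho=2^{-j}r$, $j\geq1$. For $r\leq1$ this gives
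\[
\frac1s\int_T^{T+s}g\big(t,(0,r]\big)\dd t\leq K\sqrt{\frac{r\log(2/r)}s}.
\]
On the other hand, $g(t,[0,r])\geq\Psi_r(t)\geq K^{-1}r^{1/2-\vartheta'}$ for $t\in[T,T+1]$. The difference must be carried by the origin. With $r=s^{1/\vartheta'}$ and $s$ small we obtain
\[
\frac1s\int_T^{T+s}n(t)\dd t\geq\sqrt r\Big(\frac1{Ks}-K\sqrt{\frac{\log(2/r)}s}\Big)\geq\sqrt r.
\]
The monotonicity of $e^{Kt}n(t)$ now shows that $n(t)>0$ for all $t>T$, and that
\begin{equation}\label{eq:nlower}
n(T+s)\geq K^{-1}s^{1/(2\vartheta')}\quad\text{for all }s\in(0,1].
\end{equation}

Finally, $\gamma$ decreases from infinity to zero on $(1,\frac32)$. By \eqref{eq:nupper} and \eqref{eq:nlower}, the bounds \eqref{eq:onset} hold once $\nu_-$ is close enough to $1$ and $\nu_+$ is close enough to $\frac32$. This choice depends only on the absolute constants $\vartheta$ and $\vartheta'$, and it is compatible with Theorem \ref{tm:singularity}.
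\end{proof}

\end{document}
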